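\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
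\newcommand{\fu}{\mathfrak{u}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Isosingularity conjecture for punctured curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the isosingularity conjecture of Schedler and Tirelli: on a punctured complex curve, the moduli spaces of semistable parabolic Higgs bundles and of semistable filtered local systems are \'etale locally isomorphic at corresponding points. The proof rests on a rigidity property of pro-algebraic groups that satisfy the duality of a surface with boundary. It applies equally to irregular singularities, to non-semisimple residues and to arbitrary structure groups.
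\end{abstract}

\maketitle

\section{Introduction}

Two pointed schemes are called isosingular if they have a common \'etale neighborhood. The non-abelian Hodge correspondence between Higgs bundles and local systems is not holomorphic, so there is no evident reason why it should preserve singularities. On a projective manifold it does: this is Simpson's isosingularity theorem \cite[Theorem 10.6]{Sim94}, which comes from the formality of the deformation complexes \cite{GM88,Sim92}. It is used to carry normality, symplectic singularities and obstructions to symplectic resolutions from one moduli space to the other \cite{Sim94,Tir19}.

On a punctured curve the correspondence relates parabolic Higgs bundles to filtered local systems \cite{Sim90}. Schedler and Tirelli proposed the following in \cite[\S 7]{ST22}:

\begin{conjecture}\label{conj:ST}
The moduli spaces of semistable parabolic Higgs bundles and of semistable filtered local systems of degree zero, with corresponding parameters at the punctures, are isosingular at corresponding points.
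\end{conjecture}

Let $X$ be a smooth connected projective curve of genus $g$, and $D\subset X$ a non-empty finite set. Our first theorem establishes the conjecture. The second extends the correspondence itself from polystable to semistable objects, and allows poles of any order.

\begin{theorem}\label{thm:tame}
Fix a rank, parabolic weights at the points of $D$, and conjugacy classes for the residues on the graded pieces. Let $M_{\mathrm{Dol}}$ be the moduli scheme of semistable parabolic Higgs bundles of degree zero whose residues lie in the closures of these classes. Let $M_{\mathrm B}$ be the moduli scheme of semistable filtered local systems with the corresponding data. Then $M_{\mathrm{Dol}}$ and $M_{\mathrm B}$ are isosingular at any two corresponding points.
\end{theorem}

\begin{theorem}\label{thm:wild}
The non-abelian Hodge correspondence on $(X,D)$ extends to a tensor equivalence between semistable good filtered Higgs bundles and semistable good filtered flat bundles of degree zero. This equivalence is compatible with irregular types, weights and residues, including the nilpotent parts of the residues.

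Consequently, for every linear algebraic structure group and every condition on the residues, corresponding semistable objects have equivalent deformation groupoids.
\end{theorem}

The terms in Theorem \ref{thm:wild} are defined in \S\ref{sec:curves}. Ramified irregular types are allowed, and neither theorem has a genericity assumption.

For $D=\emptyset$ the analogous statements are Simpson's \cite{Sim92,Sim94}. His proof uses the principle of two types for smooth forms, which is not available in the same form once there are punctures. On open varieties, Hodge and twistor methods describe the deformation theory at variations of Hodge structure \cite{Hai98}, for unitary local monodromy \cite{Pri16}, and for unipotent local monodromy \cite{BBT24}. In another direction, formality follows from a two-dimensional Calabi--Yau structure \cite{BMM21,Dav24}, and multiplicative quiver varieties are formally locally quiver varieties \cite{KS23}. We use the duality of a surface with boundary, and apply it to the Tannakian group of the whole category. This keeps track of the tensor product and of the residues together. In Definition \ref{def:pair} we call a group with this duality a \emph{surface pair}. The main step is:

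\begin{proposition}\label{prop:intro}
Let $(\Pi,\rho_x)$ and $(\Pi',\rho'_x)$ be surface pairs with the same peripheral groups $P_x$ and the same maximal pro-reductive quotient $R$. Assume that
\begin{itemize}
\item[(i)] for each $x$, the two homomorphisms $P_x\to R$ are conjugate;
\item[(ii)] $\dim H^1(\Pi,V)=\dim H^1(\Pi',V)$ for each irreducible representation $V$ of $R$.
\end{itemize}
Then there is an isomorphism $\Pi\cong\Pi'$ over $R$ that carries each $\rho_x$ to a conjugate of $\rho'_x$.
\end{proposition}

We prove it by bringing a single relation into normal form by successive approximation. This technique goes back to the classification of Demushkin groups \cite{Lab67}, and it also underlies the symplectic expansions of surface groups \cite{Mas12}. Here it is carried out relative to $R$, with peripheral subgroups whose images in $R$ need not be reductive. The categories in Theorem \ref{thm:wild} give surface pairs by Serre duality. Assumption (i) comes from the correspondence for polystable objects \cite{Sim90,BB04,Moc07,Moc11}, and (ii) from Riemann--Roch. No further analysis is needed.

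The normal form also gives equations for the Kuranishi spaces of polystable objects; see Corollary \ref{cor:model}. For fixed semisimple residues they are quadratic. For vector bundles it follows that the reduced moduli spaces are then normal with symplectic singularities, in the tame and in the wild case.

The isomorphisms that we construct depend on choices, and they are not induced by the homeomorphism of moduli spaces. The argument is specific to curves, and we make no claim in higher dimension.

The ground field is $\CC$. Section \ref{sec:groups} contains the proof of Proposition \ref{prop:intro} and involves no geometry. Theorems \ref{thm:tame} and \ref{thm:wild} are deduced in \S\ref{sec:curves}.

\section{Isosingularity via Rigidity of Surface Pairs}\label{sec:groups}

\subsection{Generalities on pro-algebraic groups}\label{sec:gen}

Let $\Pi$ be an affine group scheme, $U$ its pro-unipotent radical, and $R=\Pi/U$. By \cite{HM69} there is a Levi decomposition $\Pi=R\ltimes U$, and every pro-reductive subgroup of $\Pi$ is conjugate under $U$ to a subgroup of $R$. We fix such a decomposition. Write $\fu=\Lie U$, and let $\fu=\fu_1\supset\fu_2\supset\cdots$ be its closed lower central series. Then $\fu=\varprojlim\fu/\fu_k$.

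Representations are finite dimensional, and $V_\Pi$ denotes the coinvariants of $V$. A \emph{pro-representation} of $R$ is a product of representations; $\fu$ is an example. Maps between pro-representations are continuous, and tensor products are completed. Equivariant maps have closed image, equivariant surjections split, and there is a natural projection $\pr:W\to W^R$.

For a representation $V$ of $\Pi$ we have $H^i(\Pi,V)=H^i(\fu,V)^R$. Hence every class in $H^1(\Pi,V)$ is represented by an $R$-equivariant cocycle $\fu\to V$. If $U$ acts trivially on $V$, then $H^1(\Pi,V)=\Hom_R(\fu/\fu_2,V)$.

\begin{lemma}\label{lem:free}
Assume that $H^2(\Pi,V)=0$ for all $V$. If an $R$-equivariant homomorphism $\fl\to\fu$ of pro-nilpotent Lie algebras is bijective on abelianizations, then it is bijective.
\end{lemma}

\begin{proof}
It is surjective; let $\fk$ be the kernel. For a representation $V$ of $R$, the five-term exact sequence embeds $\Hom_R(\fk/[\fl,\fk],V)$ into $H^2(\fu,V)^R=0$. Thus $\fk=[\fl,\fk]$, which forces $\fk=0$.
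\end{proof}

For each $x$ in a non-empty finite set $D$, let $T_x$ be a pro-reductive group, and put $P_x=T_x\times\Ga$. A representation $V$ of $P_x$ is a representation of $T_x$ with a commuting nilpotent endomorphism $N_x$, and
$$ H^1(P_x,V)=V^{T_x}/N_xV^{T_x}. $$

\begin{definition}\label{def:pair}
A \emph{surface pair} is an affine group scheme $\Pi$ with homomorphisms $\rho_x:P_x\to\Pi$, $x\in D$, such that for every representation $V$ of $\Pi$:
\begin{itemize}
\item[(a)] $H^1(\Pi,V)$ is finite dimensional and $H^2(\Pi,V)=0$;
\item[(b)] the sequence
\begin{equation}\label{eqn:duality}
H^1(\Pi,V)\lra\bigoplus_{x\in D}H^1(P_x,V)\lra V_\Pi\lra0
\end{equation}
is exact. Here the first map is restriction, and the second is the sum of the maps induced by the inclusions $V^{T_x}\subset V$.
\end{itemize}
\end{definition}

These conditions are unchanged if each $\rho_x$ is replaced by a conjugate.

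The next constructions depend only on $R$ and on the homomorphisms $P_x\to R$. Let $n_x\in\Lie R$ be the image of the generator of $\Lie\Ga$. For each irreducible representation $V$ of $R$, choose a complement $\Sigma_x(V)$ to $n_xV^{T_x}$ in $V^{T_x}$. Extending by isotypic components, we get a decomposition
\begin{equation}\label{eqn:slice}
W^{T_x}=\Sigma_x(W)\oplus n_xW^{T_x}
\end{equation}
which is natural in the pro-representation $W$. Put
$$ B_x=\prod_{V\text{ irreducible}}V\otimes\Sigma_x(V)^*,\qquad B=\bigoplus_{x\in D}B_x. $$
There is a tautological element $b_x\in\Sigma_x(B_x)$, and evaluation at $b_x$ identifies $\Hom_R(B_x,W)$ with $\Sigma_x(W)$. Finally, let
$$ c=\sum_{x\in D}\pr(b_x)\in B^R. $$
This element is non-zero, because $\Sigma_x(\CC)=\CC$.

\begin{lemma}\label{lem:invariants}
For every pro-representation $W$ of $R$, the map $w\mapsto\pr(b_x\otimes w)$ is a bijection from $W^{T_x}\cap\ker n_x$ to $(B_x\otimes W)^R$.
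\end{lemma}

\begin{proof}
Both sides commute with products, so we may take $W$ irreducible. The target is then $\Sigma_x(W^*)^*$. Up to the factor $1/\dim W$, the map sends $w$ to the restriction of $\langle-,w\rangle$ to $\Sigma_x(W^*)$. Now $W^{T_x}$ is dual to $(W^*)^{T_x}$, and in it $\ker n_x$ is the annihilator of $n_x(W^*)^{T_x}$. The claim follows from \eqref{eqn:slice}.
\end{proof}

Let $S$ be a pro-representation of $R$ with finite multiplicities, and let $\omega\in(\bigwedge^2S)^R$. For $\varphi\in\Hom_R(S,V)$ and $\chi\in\Hom_R(S,V^*)$, denote by $\omega(\varphi,\chi)$ the image of $\omega$ under
$$ s\wedge s'\longmapsto\langle\varphi(s),\chi(s')\rangle-\langle\varphi(s'),\chi(s)\rangle. $$
We call $\omega$ \emph{non-degenerate} if this pairing is perfect for every irreducible $V$. In that case, viewing $\omega$ as a skew tensor, we get a bijection
\begin{equation}\label{eqn:contract}
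\Hom_R(S,W)\lra(S\otimes W)^R,\qquad\varepsilon\longmapsto(1\otimes\varepsilon)(\omega)
\end{equation}
for every pro-representation $W$.

\begin{remark}\label{rmk:unique}
If $\omega$ is non-degenerate, then $(S,\omega)$ is determined up to isomorphism by the multiplicities in $S$. Indeed, for $V\not\cong V^*$ the element $\omega$ gives a duality between two multiplicity spaces. For $V\cong V^*$ it gives a non-degenerate form on one multiplicity space, which is skew if $V$ is orthogonal and symmetric if $V$ is symplectic. Over $\CC$ each of these structures is classified by its dimension.
\end{remark}

\subsection{Normal form of a surface pair}\label{sec:normal}

We now describe a surface pair by generators and one relation. Let $\mathbb L(W)$ denote the free pro-nilpotent Lie algebra on $W$. We regard $\bigwedge^2W$ as its part of degree two.

\begin{proposition}\label{prop:normal}
Let $(\Pi,\rho_x)$ be a surface pair. Let $S$ be the pro-representation of $R$ in which each irreducible $V$ has multiplicity
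\begin{equation}\label{eqn:mult}
\dim H^1(\Pi,V)-\sum_{x\in D}\dim H^1(P_x,V)+\dim V^R.
\end{equation}
Then there are a non-degenerate $\omega\in(\bigwedge^2S)^R$ and an $R$-equivariant isomorphism
$$ \fu\cong\mathbb L(S\oplus B)/(c+\omega) $$
with the following property. After conjugation by an element of $U$, each $\rho_x$ maps $T_x$ into $R$ and maps the generator of $\Lie\Ga$ to $n_x+b_x$.
\end{proposition}

\begin{proof}
After conjugation we have $\rho_x(T_x)\subset R$. The generator of $\Lie\Ga$ then maps to $n_x+\nu_x$ with $\nu_x\in\fu^{T_x}$. We may still conjugate $\rho_x$ by $\exp(w)$ for $w\in\fu_k^{T_x}$, $k\geq1$. This changes $\nu_x$ by
\begin{align}
-n_xw&\pmod{\fu_{k+1}}\quad\text{in general},\label{eqn:move1}\\
[w,\nu_x]&\pmod{\fu_{k+2}}\quad\text{if }n_xw=0.\label{eqn:move2}
\end{align}
Suppose that the second component of $\nu_x$ in \eqref{eqn:slice} lies in $\fu_k$. Applying \eqref{eqn:move1} at the levels $k,k+1,\dots$, we move $\nu_x$ into $\Sigma_x(\fu)$ by an element of $\exp(\fu_k^{T_x})$. We call this \emph{normalizing at level $k$}. Since $\pr\circ n_x=0$, it changes $\pr(\nu_x)$ only by an element of $\fu_{k+1}$. We begin by normalizing at level $1$.

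\emph{Generators.} The elements $\nu_x\in\Sigma_x(\fu)$ define a map $B\to\fu$ with $b_x\mapsto\nu_x$. The restriction to $P_x$ of the class of an equivariant cocycle $h$ is the class of $h(\nu_x)$. So for a representation $V$ of $R$, the sequence \eqref{eqn:duality} reads
$$ \Hom_R(\fu/\fu_2,V)\lra\Hom_R(B,V)\lra V^R\lra0, $$
where the second map is evaluation at $c$. It follows that there is an exact sequence
\begin{equation}\label{eqn:abelian}
0\lra\CC c\lra B\lra\fu/\fu_2\lra S\lra0,
\end{equation}
whose last term has the multiplicities \eqref{eqn:mult}. None of the later modifications will change $\nu_x$ modulo $\fu_2$, so this sequence is now fixed. Choose an equivariant section $\sigma:S\to\fu$. Then $\fu$ is generated by the images of $S$ and $B$. For $\omega\in\bigwedge^2S$, write $\sigma(\omega)$ for its image under $s\wedge s'\mapsto[\sigma(s),\sigma(s')]$.

\emph{The quadratic term.} Put $\gamma=\sum_x\pr(\nu_x)$. This is the image of $c$, so it lies in $\fu_2^R$. The bracket $\bigwedge^2(S\oplus B)\to\fu_2/\fu_3$ is surjective, hence surjective on invariants. By Lemma \ref{lem:invariants}, there are $\omega\in(\bigwedge^2S)^R$ and $w_x\in\fu^{T_x}\cap\ker n_x$ with
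$$ \gamma+\sigma(\omega)+\sum_x\pr[w_x,\nu_x]\in\fu_3. $$
Conjugate $\rho_x$ by $\exp(w_x)$ and normalize at level $2$. By \eqref{eqn:move2}, the new $\gamma$ satisfies
\begin{equation}\label{eqn:quadratic}
\gamma+\sigma(\omega)\in\fu_3.
\end{equation}

\emph{Non-degeneracy.} Let $V$ be irreducible, and let $\varphi:S\to V$ be a non-zero equivariant map, regarded also as a map on $\fu$. Make $W=V^*\oplus\CC$ into a representation of $\Pi$ by letting $u\in\fu$ act as
$$ u\cdot(\xi,t)=(0,\langle\varphi(u),\xi\rangle). $$
The elements $\nu_x$ act as zero, so $P_x$ acts on $W$ through $R$. The vector $(0,1)$ lies in $\fu W$, so it vanishes in $W_\Pi$. Fix $x_0\in D$. By \eqref{eqn:duality} there is an equivariant cocycle $h=(\chi,\tau):\fu\to V^*\oplus\CC$ whose restriction to $P_{x_0}$ is the class of $(0,1)$, and whose other restrictions vanish. As $h(\nu_x)$ and $(0,1)$ lie in $\Sigma_x(W)$, this means
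$$ h(\nu_{x_0})=(0,1),\qquad h(\nu_x)=0\quad\text{for }x\neq x_0. $$
The cocycle condition says that $\chi$ vanishes on $\fu_2$ and that
$$ \tau([u,u'])=\langle\varphi(u),\chi(u')\rangle-\langle\varphi(u'),\chi(u)\rangle. $$
Thus $\chi$ factors through $S$, and $\tau$ vanishes on $\fu_3$. Since $\tau\circ\pr=\tau$, we have $\tau(\gamma)=1$. Applying $\tau$ to \eqref{eqn:quadratic} gives $\omega(\varphi,\chi)=-1$. The same argument applies to $V^*$, so $\omega$ is non-degenerate.

\emph{The higher terms.} Suppose that $\gamma+\sigma(\omega)\in\fu_{k+1}$ for some $k\geq2$. The bracket
$$ (S\oplus B)\otimes\fu_k\lra\fu_{k+1}/\fu_{k+2} $$
is surjective on invariants. By Lemma \ref{lem:invariants} and \eqref{eqn:contract}, there are $w_x\in\fu_k^{T_x}\cap\ker n_x$ and an equivariant map $\varepsilon:S\to\fu_k$ with
$$ \gamma+\sigma(\omega)+\sum_x\pr[w_x,\nu_x]+[\sigma,\varepsilon](\omega)\in\fu_{k+2}. $$
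Here $[\sigma,\varepsilon](s\wedge s')=[\sigma(s),\varepsilon(s')]+[\varepsilon(s),\sigma(s')]$. Replace $\sigma$ by $\sigma+\varepsilon$, conjugate $\rho_x$ by $\exp(w_x)$, and normalize at level $k+1$. The term quadratic in $\varepsilon$ lies in $\fu_{2k}\subset\fu_{k+2}$. So \eqref{eqn:move2} shows that now $\gamma+\sigma(\omega)\in\fu_{k+2}$.

The corrections made at the $k$-th step lie in $\fu_k$, so the process converges. In the limit $\gamma+\sigma(\omega)=0$, and we get a homomorphism $\mathbb L(S\oplus B)/(c+\omega)\to\fu$ with $b_x\mapsto\nu_x$. It is bijective on abelianizations by \eqref{eqn:abelian}, hence bijective by Lemma \ref{lem:free}.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop:intro}.}
By (i) we may assume that the two pairs induce the same homomorphisms $P_x\to R$. We can then use the same $B$, $b_x$ and $c$ for both. By (ii) the multiplicities \eqref{eqn:mult} agree. Remark \ref{rmk:unique} therefore identifies the two normal forms given by Proposition \ref{prop:normal}. \qed

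\section{Isosingularity on Punctured Curves}\label{sec:curves}

\subsection{The correspondence for semistable objects}\label{sec:semistable}

We follow the conventions of \cite{Moc11}. Fix a local coordinate $z$ at each $x\in D$. A \emph{filtered bundle} is a locally free $\cO_X(*D)$-module $E$ of finite rank, together with an increasing family of lattices $\cP_a$, $a\in\RR$, in each completed stalk $\widehat E_x$. One requires that $\cP_{a+1}=z^{-1}\cP_a$, and that $\cP_{a+\epsilon}=\cP_a$ for small $\epsilon>0$. The lattices $\cP_0$ define a vector bundle $\cP_0E$ on $X$. We put $\Gr_a=\cP_a/\cP_{<a}$ and
$$ \deg E=\deg\cP_0E-\sum_{x\in D}\ \sum_{-1<a\leq0}a\dim\Gr_a\widehat E_x. $$

For $\lambda\in\{0,1\}$, a \emph{$\lambda$-connection} is a $\CC$-linear map $\DD:E\to E\otimes\Omega_X$ with $\DD(fs)=f\,\DD s+\lambda\, s\otimes df$. It is a Higgs field for $\lambda=0$ and a flat connection for $\lambda=1$. Near $x$ write $\DD=\vartheta\otimes dz/z$.

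\begin{definition}
The pair $(E,\DD)$ is \emph{good} if at each $x\in D$, after adjoining some root $z^{1/m}$, there is a decomposition
$$ \widehat E_x[z^{1/m}]=\bigoplus_qE_q,\qquad q\in z^{-1/m}\CC[z^{-1/m}], $$
compatible with the filtration and with $\DD$, such that $\vartheta-z\partial_zq$ preserves every $\cP_aE_q$. The filtration is extended so that $\cP_{a+1/m}=z^{-1/m}\cP_a$. The pair is \emph{tame} if only $q=0$ occurs.
\end{definition}

Parabolic Higgs bundles are the tame objects for $\lambda=0$. Stability is tested on saturated $\DD$-invariant submodules with the induced filtration. Let $\cC_\lambda$ be the category of good semistable objects of degree zero, and $\cC_\lambda^{\mathrm{ps}}$ the subcategory of polystable ones. The unit object is $\one=(\cO_X(*D),\lambda d)$, filtered by the order of the pole.

The operator $\vartheta-z\partial_zq$ induces the \emph{residue} on $\Gr_aE_q$. Decompose each $\Gr_aE_q$ into the generalized eigenspaces of the residue, indexed by $\alpha\in\CC$. Taking the direct sum over $(q,a,\alpha)$ and the union over $m$, we obtain:
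\begin{itemize}
\item a free module $\gr_xE$ of rank $\rk E$ over $\CC[z^\QQ]$, graded by the triples $(q,a,\alpha)$, where $z^r$ has degree $(0,-r,\lambda r)$;
\item a compatible continuous action of the Galois group of the roots of $z$;
\item a commuting nilpotent endomorphism $N_x$ of degree zero, namely the nilpotent part of the residue.
\end{itemize}
Such data with $N_x=0$ form a neutral Tannakian category, with fiber functor $z^r\mapsto1$. It is semisimple, by averaging over the Galois group. The change of grading
\begin{equation}\label{eqn:table}
(q,a,\alpha)\longmapsto(2q,\ a+2\operatorname{Re}\alpha,\ \alpha-\bar\alpha-a)
\end{equation}
identifies this category for $\lambda=0$ with the one for $\lambda=1$. Let $T_x$ be their common Tannakian group, and $P_x=T_x\times\Ga$. Then for both values of $\lambda$ we may regard $\gr_xE$ as a representation of $P_x$. It records the irregular type, the weights and the residues of $E$ at $x$.

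The analytic input is the non-abelian Hodge correspondence in the following form.

\begin{theorem}[Simpson, Biquard--Boalch, Mochizuki]\label{thm:NAH}
The categories $\cC_\lambda^{\mathrm{ps}}$ are closed under tensor products and duals, and harmonic metrics define a tensor equivalence $\Phi:\cC_0^{\mathrm{ps}}\to\cC_1^{\mathrm{ps}}$. Moreover, for each $x\in D$ there is a tensor functor $\cG_x$ from $\cC_0^{\mathrm{ps}}$ to holomorphic families of representations of $P_x$ parametrized by $\lambda\in\CC$, such that:
\begin{itemize}
\item[(i)] the fibers of $\cG_x$ at $0$ and $1$ are $\gr_x$ and $\gr_x\circ\,\Phi$;
\item[(ii)] the Jordan type of $N_x$ on $\cG_x(E)$ does not depend on $\lambda$.
\end{itemize}
\end{theorem}

The equivalence and the rule \eqref{eqn:table} are due to \cite{Sim90} in the tame case, and to \cite{BB04,Moc11,Moc21} in the wild case. The family $\cG_x(E)$ consists of the graded pieces of the KMS structure of the harmonic bundle, whose formation commutes with morphisms and tensor products. See \cite[Chapters 7, 8 and 12]{Moc07} and \cite[Chapters 8, 9 and 11]{Moc11}. In the ramified case it is formed after adjoining $z^{1/m}$, and it inherits the Galois action.

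\begin{lemma}\label{lem:tannaka}
The category $\cC_\lambda$ is neutral Tannakian, its semisimple objects are the polystable ones, and $\gr_x:\cC_\lambda\to\Rep(P_x)$ is an exact tensor functor.
\end{lemma}

\begin{proof}
For $q\neq q'$ there is no non-zero map commuting with $\DD$ between subquotients of $E_q$ and $E_{q'}$. So a $\DD$-invariant submodule is the sum of its intersections with the $E_q$. Hence saturated subobjects of good objects, and the quotients by them, are good.

The usual comparison of the degrees of the image and the coimage shows that morphisms in $\cC_\lambda$ have constant rank and are strict for the filtrations. Thus $\cC_\lambda$ is abelian of finite length, its simple objects are the stable ones, and $\gr_x$ is exact. The tensor product of two objects is an iterated extension of tensor products of stable objects, so it is semistable by Theorem \ref{thm:NAH}. Passing to graded pieces commutes with tensor products. The fiber at a point of $X\setminus D$ is a fiber functor.
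\end{proof}

Write $\cC_\lambda=\Rep(\Pi_\lambda)$. The functors $\gr_x$ define homomorphisms $\rho_{\lambda,x}:P_x\to\Pi_\lambda$ up to conjugation.

\begin{proposition}\label{prop:pair}
For $\lambda\in\{0,1\}$, $(\Pi_\lambda,\rho_{\lambda,x})$ is a surface pair. For every $E\in\cC_\lambda$,
\begin{equation}\label{eqn:RR}
\dim H^1(\Pi_\lambda,E)-\dim H^0(\Pi_\lambda,E)=(2g-2+|D|)\rk E+\sum_{x\in D}\sum_qs(q)\rk E_q,
\end{equation}
where $s(q)\in\QQ_{\geq0}$ is the order of the pole of $q$ in the coordinate $z$.
\end{proposition}

\begin{proof}
Grouping the $E_q$ according to $s=s(q)$ and taking Galois invariants, we get a decomposition $\widehat E_x=\bigoplus_sE^s$. The operator $\vartheta$ preserves each $\cP_aE^0$. For $s>0$ it maps $\cP_aE^s$ bijectively onto $\cP_{a+s}E^s$, because on $E_q$ it is the multiplication by $z\partial_zq$ plus an operator that preserves the filtration. Let $K=[K^0\xrightarrow{\DD}K^1]$ be the complex which equals $[E\to E\otimes\Omega_X]$ outside $D$, and whose completed stalk at $x$ is
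$$ \bigoplus_s\cP_0E^s\lra\bigoplus_s\cP_sE^s\otimes\frac{dz}z. $$
Define $K_c\subset K$ in the same way, with $\cP_{<0}$ and $\cP_{<s}$. Both complexes are exact functors of $E$.

We have $\HH^0(K)=\Hom(\one,E)$. An extension of $\one$ by $E$, as filtered bundles with $\lambda$-connection, is described by local lifts $e\in\cP_0$ of $1$ and the sections $\DD e$ of $E\otimes\Omega_X$. It is good if and only if $\DD e\in K^1$. Indeed, either condition says that after adding an element of $\bigoplus_{s>0}\cP_0E^s$ to $e$ we have $\vartheta e\in\cP_0E^0$. Extensions are automatically semistable, so
$$ \HH^1(K)=\Ext^1_{\cC_\lambda}(\one,E)=H^1(\Pi_\lambda,E). $$

The quotient $K/K_c$ is supported on $D$. Its summands with $s>0$ are acyclic, and its summand with $s=0$ is the residue acting on $\Gr_0E^0$. The generalized kernel of this residue is $(\gr_xE)^{T_x}$. We obtain an exact sequence
\begin{equation}\label{eqn:long}
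H^1(\Pi_\lambda,E)\lra\bigoplus_xH^1(P_x,\gr_xE)\stackrel{\delta}{\lra}\HH^2(K_c)\lra\HH^2(K)\lra0.
\end{equation}
The first map sends an extension to the classes of $\vartheta e$, so it is the restriction map.

The space $\HH^2(K_c)$ is the cokernel of $\DD:H^1(X,K_c^0)\to H^1(X,K_c^1)$. We compute its dual using r\'epartitions. By Serre duality, a functional on $H^1(X,K_c^1)$ is the sum of the residues of the pairing with a rational section $\xi$ of $E^\vee$ satisfying $\langle\xi,K_c^1\rangle\subset\Omega_X$. For every r\'epartition $t$ of $E$,
$$ \sum_{y\in X}\res_y\langle\xi,\DD t\rangle=-\sum_{y\in X}\res_y\langle\DD\xi,t\rangle. $$
So the functional vanishes on the image of $\DD$ if and only if $\DD\xi=0$. The condition $\langle\xi,K_c^1\rangle\subset\Omega_X$ implies that $\xi$ is regular outside $D$ and maps $\cP_{<0}\widehat E_x$ into $z\CC[[z]]$. This says that $\xi$ respects the filtrations. Conversely, a morphism $E\to\one$ kills $E^s$ for $s>0$, and hence satisfies the condition. Therefore
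$$ \HH^2(K_c)=\Hom(E,\one)^*=E_{\Pi_\lambda}. $$

Up to a sign independent of $x$, the map $\delta$ sends $v\in(\gr_xE)^{T_x}$ to the functional $\xi\mapsto\res_x\langle\xi,v\,dz/z\rangle=\xi(v)$. Thus $\delta$ is the second map in \eqref{eqn:duality}. It is surjective, since $T_x$ is pro-reductive and $D\neq\emptyset$. Now \eqref{eqn:long} gives Definition \ref{def:pair} (b), and also $\HH^2(K)=0$.

The last vanishing shows that $H^1(\Pi_\lambda,-)$ is right exact. Any class in $H^2(\Pi_\lambda,E)$ is killed by some embedding $E\subset E'$ in $\cC_\lambda$, so it is the boundary of a class in $H^1(\Pi_\lambda,E'/E)$. By right exactness it is zero. This gives (a).

Finally, $K^0\otimes\Omega_X(D)$ has colength $\sum_x\sum_s\dim(\cP_sE^s/\cP_0E^s)$ in $K^1$. Because of $\vartheta$, the dimension of $\cP_{(j+1)s}E^s/\cP_{js}E^s$ does not depend on $j$. Summing over $0\leq j<m$ with $ms$ an integer, we find that it equals $s\rk E^s$. Riemann--Roch applied to $\chi(K^1)-\chi(K^0)$ yields \eqref{eqn:RR}.
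\end{proof}

The equivalence $\Phi$ identifies the maximal pro-reductive quotients of $\Pi_0$ and $\Pi_1$. Call this group $R$.

\begin{lemma}\label{lem:conjugate}
The homomorphisms $P_x\to R$ induced by $\rho_{0,x}$ and $\rho_{1,x}$ are conjugate.
\end{lemma}

\begin{proof}
Let $G$ be a quotient of $R$ of finite type, with Lie algebra $\fg$. The restriction of $\cG_x$ to $\Rep(G)$ is a holomorphic principal $G$-bundle on $\CC$ with an action of $P_x$. Locally in $\lambda$, it is a holomorphic family of homomorphisms $P_x\to G$. The multiplicities of $T_x$ in a faithful representation of $G$ are constant, so $T_x$ acts through a fixed reductive quotient. Homomorphisms from a reductive group are rigid up to conjugation. Locally we may therefore assume that $T_x\to G$ is constant.

Then $N_x$ is a holomorphic family of nilpotent elements of the reductive Lie algebra $\fg^{T_x}$. The rank of $\ad N_x$ on $\fg$ is constant by Theorem \ref{thm:NAH} (ii). By semicontinuity, it is also constant on the direct summand $\fg^{T_x}$. There are finitely many nilpotent orbits, and each is closed in the union of the orbits of the same dimension. So the orbit of $N_x$ is locally constant. It follows that the two homomorphisms are conjugate in $G$.

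As $G$ varies, the sets of conjugating elements form an inverse system of cosets of algebraic subgroups. Such cosets satisfy the descending chain condition, and they are preserved by images and by non-empty intersections and preimages. The inverse limit is thus non-empty \cite[III, \S7.4, Theorem 1]{Bou68}.
\end{proof}

\subsection{Isosingularity for moduli spaces}\label{sec:moduli}

Let $G$ be a linear algebraic group. A \emph{semistable $G$-object} is an exact tensor functor $\Rep(G)\to\cC_\lambda$, that is, a homomorphism $\rho:\Pi_\lambda\to G$ up to conjugation. Let $L_x\subset G$ be the centralizer of the image of $T_x$. A \emph{condition on the residues} is a collection $Z=(Z_x)$ of $L_x$-stable locally closed subschemes $Z_x\subset\Lie L_x$ containing the respective elements $N_x$.

Let $(A,\fm)$ be a local Artinian $\CC$-algebra with residue field $\CC$, and consider the lifts $\rho_A:\Pi_\lambda\to G(A)$ of $\rho$. The restriction of $\rho_A$ to $T_x$ is conjugate, by an element congruent to $1$, to the constant lift. After this conjugation, $N_x$ is an $A$-point of $\Lie L_x$, well defined up to $L_x(A)$. We let $\Def^Z_\rho(A)$ be the groupoid of those lifts for which $N_x\in Z_x(A)$ for all $x$. Its morphisms are given by conjugation in $G(A)$.

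\begin{remark}\label{rmk:families}
For $G=\GL_n$ these are the usual deformations with fixed weights and irregular types. Such a deformation over $A$ is an iterated extension of its closed fiber, so it is an object of $\cC_\lambda$ with an action of $A$. Conversely, suppose that $E_A\in\cC_\lambda$ has an action of $A$ for which one fiber is free. Then $M\mapsto E_A\otimes_AM$ is an exact functor from finite $A$-modules to $\cC_\lambda$. By strictness, the lattices of $E_A$ and their graded pieces are flat over $A$.
\end{remark}

\noindent{\bf Proof of Theorem \ref{thm:wild}.}
By Proposition \ref{prop:pair}, $\Pi_0$ and $\Pi_1$ are surface pairs. Lemma \ref{lem:conjugate} is assumption (i) of Proposition \ref{prop:intro}. The functor $\Phi$ preserves $H^0$, and by \eqref{eqn:table} it preserves the right hand side of \eqref{eqn:RR}. So assumption (ii) holds as well.

We obtain an isomorphism $\Pi_0\cong\Pi_1$ over $R$ that matches the homomorphisms $\rho_{\lambda,x}$ up to conjugation. In other words, $\Phi$ extends to a tensor equivalence
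$$ \Psi:\cC_0\lra\cC_1 $$
such that $\gr_x\circ\,\Psi$ and $\gr_x$ are isomorphic as tensor functors to $\Rep(P_x)$. The groupoids $\Def_\rho^Z$ depend only on $\Pi_\lambda$ and on the conjugacy classes of the $\rho_{\lambda,x}$. Hence $\Psi$ identifies them, functorially in $A$. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm:tame}.}
Let $E$ be a polystable parabolic Higgs bundle representing a point of $M_{\mathrm{Dol}}$. Over an Artinian base, a matrix splits into blocks according to the eigenvalues of its reduction. It lies in the closure of a given conjugacy class if and only if each block, minus its eigenvalue, lies in the closure of the appropriate nilpotent orbit. So the condition that defines $M_{\mathrm{Dol}}$ is a condition $Z$ on the residues. By Remark \ref{rmk:families}, $\Def^Z_E$ is the deformation groupoid of $E$ in the moduli stack.

The Riemann--Hilbert functor is an equivalence from the tame objects of $\cC_1$ to the semistable filtered local systems of degree zero \cite[\S\S 3, 5]{Sim90}. It replaces the residue $\alpha+N_x$ by the monodromy $\exp(-2\pi i(\alpha+N_x))$. The exponential identifies the formal neighborhoods of the nilpotent cone and of the unipotent variety, together with their orbit closures. By Theorem \ref{thm:wild}, the two moduli stacks therefore have equivalent deformation groupoids at $E$ and at the corresponding filtered local system.

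The schemes $M_{\mathrm{Dol}}$ and $M_{\mathrm B}$ are constructed as GIT quotients \cite{Yok93,HS23}, and they are good moduli spaces for these stacks. Let $M$ be either of them, and $\Gamma$ the reductive automorphism group of the given polystable object. By the slice theorem \cite{AHR20}, \'etale locally on $M$ the stack is $[\Spec Q/\Gamma]$ and $M$ is $\Spec Q^\Gamma$. The object corresponds to a $\Gamma$-fixed maximal ideal $\mathfrak n\subset Q$. Thus the completed local ring of $M$ is
$$ \varprojlim_k\,(Q/\mathfrak n^k)^\Gamma. $$
This is the ring of rules that assign, functorially in $A$, an element of $A$ to each isomorphism class of deformations over $A$. It depends only on the deformation groupoid. So the two completed local rings are isomorphic, and Artin approximation \cite[Corollary 2.6]{Art69} provides a common \'etale neighborhood. \qed

\begin{remark}\label{rmk:wild}
The last paragraph uses only the existence of good moduli spaces of finite type. Wherever these exist, it gives isosingularity in the wild case and for reductive structure groups as well.
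\end{remark}

We end with the local equations, which are the same for $\lambda=0$ and $\lambda=1$.

\begin{corollary}\label{cor:model}
Let $G$ be reductive with Lie algebra $\fg$, and let $\rho:\Pi_\lambda\to G$ factor through $R$. Let $\Gamma\subset G$ be the centralizer of its image. Then $H=\Hom_R(S,\fg)$ is a symplectic representation of $\Gamma$, with quadratic moment map $\mu:H\to\Lie\Gamma$. The groupoid $\Def^Z_\rho$ is the deformation groupoid of the origin in the quotient by $\Gamma$ of the scheme
$$ \Big\{(h,\nu)\in H\times\prod_{x\in D}\Sigma_x(\fg)\ \Big|\ \mu(h)+\sum_x\pr(\nu_x)=0,\ \ d\rho(n_x)+\nu_x\in Z_x\Big\}. $$
In particular, if the residues are semisimple with fixed conjugacy classes, then the local model is $[\mu^{-1}(0)/\Gamma]$. If in addition $G=\GL_n$, then the reduced moduli space is \'etale locally a Nakajima quiver variety, so it is normal with symplectic singularities.
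\end{corollary}

\begin{proof}
After conjugation, a lift $\rho_A$ agrees with $\rho$ on $R$. It is then given by an $R$-equivariant homomorphism $\fu\to\fg\otimes\fm$, and the remaining isomorphisms come from $\Gamma(A)$. By Proposition \ref{prop:normal}, such a homomorphism is a pair $(h,\nu)$ satisfying $h(\omega)+\sum_x\pr(\nu_x)=0$ in $\fg^R\otimes\fm=\Lie\Gamma\otimes\fm$.

An invariant non-degenerate symmetric form on $\fg$ turns $\omega$ into a symplectic form on $H$. The identity $\langle\xi,[u,u']\rangle=\langle[\xi,u],u'\rangle$ shows that $\mu(h)=h(\omega)$ is a moment map for it. Fixing semisimple residues means taking $Z_x=\{0\}$, which forces $\nu=0$.

For $G=\GL_n$, the group $\Gamma$ is a product of groups $\GL_{m_i}$, and $H$ is a sum of the representations $\Hom(\CC^{m_i},\CC^{m_j})$. Its symplectic form makes $H$ the representation space of a doubled quiver. The last assertion now follows from the slice theorem and from \cite{CB03,BS21}.
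\end{proof}

\end{document}
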